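\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Select}{\textsc{Select}}
\newcommand{\Refine}{\textsc{Refine}}

\title{Compressed Sensing of Lempel--Ziv Compressible Signals\\ via Sampled Dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study compressed sensing for signals that a dictionary compressor such as LZ77 describes with few phrases. A signal of length $n$ with $k$ phrases is determined by $\tilde O(k)$ linear measurements, but earlier decoders that reach this bound either search exhaustively or assume a procedure for projecting onto the codebook. We give a polynomial time decoder. Over the reals it uses $O(k\log^7 n)$ nonadaptive measurements and recovers such a signal exactly. On an arbitrary signal, its $\ell_2$ error is within a factor $O(\sqrt{\log n})$ of the best approximation with $k$ phrases. Over finite fields we obtain efficiently decodable linear codes of redundancy $\tilde O(k)$ that correct every additive error with $k$ phrases, whatever its Hamming weight. In both cases the number of measurements is optimal up to logarithmic factors.

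The decoder learns approximate copies of the signal's substrings, from short to long, out of sketches of randomly sampled windows. A substring that occurs often can be found in a sparser sample, where there is less interference. This offsets the number of times its error is later copied.
\end{abstract}

\section{Introduction}

\paragraph{Compressed sensing.} In compressed sensing a signal $x$ of length $n$ is observed only through a short vector $Ax$ of linear measurements, from which a decoder must reconstruct it \cite{CRT,Don}. Linearity matters whenever the signal is never available in one place. The measurements can be taken by a physical device, maintained under updates that arrive in any order, or added up across machines. The classical theory treats sparse signals. If $x$ has $k$ nonzero entries, then $O(k\log(n/k))$ measurements and polynomial time suffice, and the guarantee degrades gracefully when $x$ is only close to sparse.

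\paragraph{Universal compressed sensing.} Many compressible signals are not sparse. General purpose compressors mostly exploit repetition: LZ77 \cite{ZL} cuts its input into phrases, each of which is a single symbol or a copy of something that began earlier. This covers sparse, piecewise constant and periodic signals, as well as any signal assembled from pieces of itself. One would like a single sensing scheme whose number of measurements follows the description length of the individual signal.

Such schemes exist if computation is ignored. Jalali, Maleki and Baraniuk \cite{JMB} show that it suffices to look for the signal of least Kolmogorov complexity that agrees with the measurements. They leave practical decoding open, and remark that it might require restricting to stochastic signals. Beygi, Jalali, Maleki and Mitra \cite{BJMM} ask whether a given compression code can be turned into a polynomial time recovery algorithm. They show that it can if the compressor maps every input to, or close to, its nearest codeword. We know of no such procedure for the signals with $k$ LZ77 phrases, and trying all parses takes time $n^{O(k)}$. To our knowledge it was open whether these signals can be recovered in polynomial time from even $\poly(k,\log n)$ measurements, either stably over $\R$ or exactly over a small field.

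We show that $\tilde O(k)$ measurements suffice in both models.\footnote{Throughout, $\tilde O$ hides powers of $\log n$ only.} Our results hold for the larger class of signals with a \emph{string attractor} of size $k$ \cite{KP}, so they also apply to grammar compression and to the run-length Burrows--Wheeler transform.

\paragraph{Real model.} In the first model $x\in\R^n$ is arbitrary, and the decoder competes with the closest signal $y$ that has an attractor of size $k$. From $O(k\log^7 n)$ measurements we compute, with probability $1-n^{-k}$, a vector $\hat x$ such that
\[
\|x-\hat x\|_2\le O(\sqrt{\log n})\cdot\|x-y\|_2 .
\]
There is no additive term, and neither the number of measurements nor the number of arithmetic operations depends on the magnitudes of the entries. In particular, compressible signals are recovered exactly. We also obtain an $O(\log n)$ approximation in $\ell_1$. These results appear in Section~\ref{sec:real}.

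\paragraph{Finite field model.} In the second model the signal and the measurements lie in $\F_q$, and error is Hamming distance. Here $O(k\log^9 n)$ measurements give an $O(\log n)$ approximation, and one matrix recovers all signals with $k$ phrases at once. The kernel of this matrix is a code that corrects every additive error with $k$ phrases, even one that changes all $n$ symbols. The phrases may also be copied from a reference string known only to the decoder. We treat this model in Section~\ref{sec:finite}, where we also record that $\Omega(k)$ measurements are necessary in both models.

\paragraph{Scope.} We settle the question of efficient universal sensing, up to logarithmic factors, when description length is measured by a dictionary compressor and the matrix may be designed for the purpose. We make no claim for Kolmogorov complexity, or for the matrices with independent entries used in \cite{JMB,BJMM}. Because of the logarithmic factors, our bounds concern highly repetitive signals and say nothing about sources of positive entropy rate.

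\subsection{Related Work}

The closest work is the line on description length in compressed sensing. It goes back to Donoho, Kakavand and Mammen \cite{DKM}, and includes \cite{JMB}, the exhaustive search decoder for a general code of Jalali and Maleki \cite{JM}, and the projected gradient method of \cite{BJMM}. For stationary sources, Zhu, Baron and Duarte \cite{ZBD} and Jalali and Poor \cite{JP} minimize an empirical entropy instead. Model-based compressed sensing \cite{BCDH,HIS} gives efficient decoders for structured sparse signals, given exact or approximate projections onto the model. Our decoder never projects onto the set of compressible signals. We also make no stochastic assumption, and the repeated pieces may have any lengths and offsets.

Over finite alphabets, Csisz\'ar \cite{Csi} showed that linear maps compress memoryless sources universally, and Lapidoth and Ziv \cite{LZ} analyzed a universal channel decoder based on Lempel--Ziv parsing. Both decoders search exponentially large sets. Guruswami, Nakkiran and Sudan \cite{GNS} give efficient linear compression for a known hidden Markov source. Fici, Prezza and Venturini \cite{FPV} reconstruct compressible strings from substring queries, which are adaptive and nonlinear. In document exchange \cite{CPSV,IMS}, hashes of blocks are matched against a string that the decoder already holds. Our difficulty is that the source of each copy is itself part of the unknown signal.

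Several of our ingredients are known. Kempa and Prezza \cite{KP} cover the substrings of each length by neighborhoods of an attractor, and Lemma~\ref{lem:classes} is a version of their argument. Subsampling at geometrically decreasing rates is standard in streaming \cite{IW}. So are testing candidate corrections against a sketch of the residual \cite{GGIKMS,TGIK} and shrinking the residual in rounds with fresh measurements \cite{GLPS}. In $\ell_2$ we choose among candidates with Audibert's star estimator \cite{Aud}, using a geometric inequality of the kind proved by Liang, Rakhlin and Sridharan \cite{LRS}. Our contributions are the construction of approximate dictionaries from sampled windows, the analysis of how their errors accumulate, and a procedure that turns the resulting linear convergence into exact recovery.

\section{Preliminaries / Tools}

Signals lie in $\F^n$, where $\F$ is $\R$ or a field $\F_q$ with $q\le n^{O(1)}$. We measure error by one of three \emph{weights} $w$. Each comes with an exponent $\kappa$ that enters our bounds:
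\[
w(v)=\|v\|_2^2\ \ (\kappa=2),\qquad w(v)=\|v\|_1\ \ (\kappa=3),\qquad w(v)=|\{i:v_i\neq0\}|\ \ (\kappa=4).
\]
The first two are used over $\R$ and the third over $\F_q$. Each weight is a sum over coordinates and satisfies $w(u+v)\le 2w(u)+2w(v)$.

Positions are indexed by $\Z_n$. A \emph{window} is a cyclic interval $I=[i,i+m)$ with $m\le n$, and $v_I$ is the string of length $m$ that $v$ spells on it. The word \emph{substring} has its usual, noncyclic meaning. For $U\subseteq\Z_n$, the vector $v^U\in\F^n$ agrees with $v$ on $U$ and is zero elsewhere.

We assume that $n$ exceeds a suitable constant and that $1\le k\le n$. For small $n$ or $k>n$ the identity matrix meets all of our bounds. Logarithms are base two, and we fix
\[
\Lambda=\lceil\log n\rceil,\qquad \eta=\frac1{2500\Lambda},\qquad K=\frac{2(k+1)}{\eta}.
\]
The decoder knows the random choices that define the matrix. Over $\R$, arithmetic operations, comparisons and square roots have unit cost. Over $\F_q$, running time is ordinary bit complexity. The exponents of our polynomial time bounds do not depend on $k$.

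\subsection{Lempel--Ziv Parsing and String Attractors}

Let $z(y)$ be the least number of phrases into which $y$ can be cut so that each phrase is a single symbol or has another occurrence starting further left.

\begin{definition}[Attractor \cite{KP}]
A set $\Gamma$ of positions is an \emph{attractor} of $y$ if every substring of $y$ has an occurrence that contains a position of $\Gamma$. We write $\gamma(y)$ for the least size of an attractor.
\end{definition}

The leftmost occurrence of a substring cannot lie inside a copied phrase, so it contains the last position of some phrase. Hence $\gamma(y)\le z(y)$. Up to constant factors, $\gamma(y)$ is also at most the size of any grammar generating only $y$, and at most the number of runs in the Burrows--Wheeler transform of $y$ \cite{KP}. Substrings of length one show that $y$ takes at most $\gamma(y)$ distinct values. Our benchmark is
\[
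\err_k(x)=\min\{w(x-y):\gamma(y)\le k\}.
\]
An attractor of $y$ is also an attractor of every vector that is constant on the level sets of $y$. Over $\R$ the minimum therefore ranges over a finite union of subspaces, and is attained.

The property of attractors that we need is that windows fall into few classes, and that any member of a class contains nearly all of any other.

\begin{lemma}\label{lem:classes}
Let $\gamma(y)\le k$, $2m\le n$ and $h=\lfloor\eta m\rfloor$. Then $\Z_n$ can be partitioned into at most $K$ classes so that, whenever $i$ and $j$ are in the same class, $y_{[j+h,\,j+2m-h)}$ is a substring of $y_{[i,\,i+2m)}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an attractor of size at most $k$. A window that avoids position $0$ spells a substring of $y$. So for every $i$ there are $a_i\in\Gamma\cup\{0\}$ and $0\le o_i<2m$ such that the windows of length $2m$ starting at $i$ and at $a_i-o_i$ spell the same string. Classify $i$ by the pair $(a_i,\lfloor o_i/(h+1)\rfloor)$. Since $h+1>\eta m$, the second entry takes at most $2/\eta$ values. If $i$ and $j$ are in the same class, the windows at $a_i-o_i$ and $a_j-o_j$ differ by a shift of at most $h$. Removing $h$ positions from both ends of the second leaves a subinterval of the first.
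\end{proof}

\subsection{Selection Sketches}

A \emph{Gaussian matrix} with $s$ rows has independent $N(0,1/s)$ entries. We use the following standard property.

\begin{fact}[See \cite{Woo}]\label{fact:gauss}
Let $V\subseteq\R^n$ be a fixed subspace of dimension $d$, and let $G$ be a Gaussian matrix with $O(\varepsilon^{-2}(d+\log(1/\beta)))$ rows. With probability at least $1-\beta$, all $u,u'\in V$ satisfy $|\langle Gu,Gu'\rangle-\langle u,u'\rangle|\le\varepsilon\|u\|_2\|u'\|_2$.
\end{fact}

Our decoder repeatedly sees a sketch of a noisy vector $v$ and must choose a candidate close to an underlying clean vector $v'$. These choices are nested to depth about $\log n$, so each may lose only a factor $1+\eta$ against the best candidate. The next lemma provides this, and is proved in Appendix~\ref{app:select}.

\begin{lemma}\label{lem:select}
For every $M\ge1$ and $0<\beta<1$ there are a random matrix $S$ with $s=O(\log^{\kappa-1}n\cdot\log(nM/\beta))$ rows and a procedure \Select, running in time $\poly(n,M,s)$, with the following property. Fix $v\in\F^n$ and a nonempty set $C\subseteq\F^n$ of at most $M$ candidates. Given $S$, $Sv$ and $C$, the procedure outputs a vector $c$ that is a candidate or, over $\R$, a convex combination of two candidates. With probability at least $1-\beta$,
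\begin{equation}\label{eq:select}
w(v'-c)\le(1+\eta)\min_{c^*\in C}w(v'-c^*)+21\,w(v-v')\qquad\text{for all }v'\in\F^n.
\end{equation}
\end{lemma}

We call $S$ a \emph{selection sketch} with failure probability $\beta$, and say that a call to \Select{} \emph{succeeds} if \eqref{eq:select} holds.

\section{Real Signals}\label{sec:real}

\begin{definition}[Real model]
A scheme in the \emph{real model} is a distribution over real matrices $A$ with $n$ columns, together with a decoder. The signal $x\in\R^n$ is fixed before $A$ is drawn. Given $Ax$, the decoder must output $\hat x$ with $w(x-\hat x)$ small compared with $\err_k(x)$.
\end{definition}

The main step of our scheme, \Refine, takes an estimate $\hat x$ and roughly halves the weight of the residual $x-\hat x$. It builds dictionaries $D_0,D_1,\dots$ of strings whose lengths nearly double from one level to the next. Concatenating all pairs from $D_\ell$ would give a dictionary of twice the length and the same quality, but would square its size. We use the measurements to decide which pairs to keep. We sample windows, fit both halves of each sampled window from $D_\ell$, and keep the slightly shorter substrings of the results. By Lemma~\ref{lem:classes}, one well fitted window then takes care of its whole class, at every offset.

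The lengths are given by
\[
m_0=1,\qquad h_\ell=\lfloor\eta m_\ell\rfloor,\qquad m_{\ell+1}=2m_\ell-2h_\ell,
\]
and $L$ is the first index with $2m_L>n$. Thus $m_L\le n$. Since $m_{\ell+1}\ge2(1-\eta)m_\ell$, we have $L+1\le2\Lambda$. The \emph{rates} are the numbers $2^{-j}$ for $2\le j\le\lceil\log(n/\eta)\rceil$, and we set $R=65K/\eta$. Algorithm~\ref{alg:refine} states \Refine{} for all three weights, as we reuse it in Section~\ref{sec:finite}. All random choices are independent. The parameter $M$ of the selection sketches is a fixed polynomial in $n$ that bounds every candidate set below.

\begin{algorithm}[ht]
\caption{\Refine}\label{alg:refine}
\textbf{Measurements.}
\begin{itemize}
\item For each level $0\le\ell<L$ and each rate $\rho$, create $R$ \emph{cells}. A cell puts each $i\in\Z_n$ in a set $P$ independently with probability $\rho$, and sets $U=\bigcup_{i\in P}[i,i+2m_\ell)$. It draws a selection sketch $S$ with failure probability $1/(8n)$ and records $S(x^U)$.
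\item Record $S_{\rm top}x$, where $S_{\rm top}$ is a selection sketch with failure probability $n^{-6k}$. Over $\R$, also record $G_0x$, where $G_0$ is Gaussian with $\Theta(k\log n)$ rows.
\end{itemize}
\textbf{Decoding,} given an estimate $\hat x$. By linearity, the same measurements of $r=x-\hat x$ are available.
\begin{itemize}
\item Over $\F_q$, let $D_0=\F_q$. Over $\R$, let $\theta=\eta\|G_0r\|_2/(2n)$ and $D_0=\{\hat x_i+j\theta: i\in\Z_n,\ j\in\Z,\ |j|\le4n/\eta\}$.
\item For $\ell=0,\dots,L-1$:
\begin{itemize}
\item For each cell of level $\ell$, each $i\in P$, and each of the two halves $I$ of $[i,i+2m_\ell)$, run \Select{} on $S(r^U)$. There is one candidate for each $d\in D_\ell$, equal to $d-\hat x_I$ on $I$ and zero elsewhere. If the output is $c$, the \emph{fit} of $I$ is $\hat x_I+c_I$. The fit of the window is the concatenation of the fits of its halves.
\item Let $D_{\ell+1}$ consist of the zero string of length $m_{\ell+1}$ and all substrings of that length of the fits of these windows.
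\end{itemize}
\item For each $i\in\Z_n$ and $d,d'\in D_L$, form the vector that spells the first $n$ symbols of $dd'$ on the window $[i,i+n)$. Run \Select{} on $S_{\rm top}x$ with these candidates and return its output $\hat x'$.
\end{itemize}
\end{algorithm}

Simply repeating \Refine{} would take a number of rounds that grows with the signal-to-noise ratio. To avoid this we use the fact that a compressible signal has at most $k$ distinct values. Algorithm~\ref{alg:real} discovers its level sets one split at a time, and reuses the same $O(\log n)$ copies of \Refine{} for every split.

\begin{algorithm}[ht]
\caption{Recovery over $\R$}\label{alg:real}
\begin{itemize}
\item Take the measurements of $t=\lceil2\log(20n^2)\rceil$ independent copies of \Refine. Let $\mathcal E(\hat x)$ be the result of applying their decoders in sequence, starting from $\hat x$.
\item Record $Gx$ and $S_{\rm fin}x$, where $G$ is Gaussian with $\Theta(k\log n)$ rows and $S_{\rm fin}$ is a selection sketch with failure probability $n^{-2k}$.
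\item Let $\Pi$ be the partition of $\Z_n$ with one part. Repeat $k$ times:
\begin{itemize}
\item Let $x_\Pi$ minimize $\|Gx-Gv\|_2$ over the vectors $v$ that are constant on each part of $\Pi$, breaking ties by least norm. Compute $u=\mathcal E(x_\Pi)$ and add it to a list.
\item Sort the entries of $u$ within each part. Find the largest gap between consecutive entries of a part, and split that part at the gap. Do nothing if there is no positive gap.
\end{itemize}
\item Run \Select{} on $S_{\rm fin}x$ with the list as candidates, and return its output.
\end{itemize}
\end{algorithm}

\begin{theorem}\label{thm:real}
Let $p\in\{1,2\}$ and $w(v)=\|v\|_p^p$. Algorithm~\ref{alg:real} takes $O(k\log^7n)$ nonadaptive linear measurements if $p=2$, and $O(k\log^8n)$ if $p=1$. It decodes in time $\poly(n)$. For every $x\in\R^n$, with probability at least $1-n^{-k}$ its output satisfies
\[
\|x-\hat x\|_p\le O(\log^{1/p}n)\cdot\min_{\gamma(y)\le k}\|x-y\|_p .
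\]
\end{theorem}

We note two consequences first. The comparison of $\gamma$ with the usual measures of compressibility gives the following.

\begin{corollary}
Suppose that $x\in\R^n$ has at most $k$ LZ77 phrases, or a grammar of size $k$, or $k$ runs in its Burrows--Wheeler transform. Then $x$ is recovered exactly, in polynomial time and with probability at least $1-n^{-k}$, from $O(k\log^7n)$ measurements.
\end{corollary}

The failure probability is also small enough for a union bound. Over an alphabet of size $\sigma\le n^{O(1)}$, at most $(n^2+\sigma+1)^k\le n^{ck}$ strings have $k$ or fewer phrases, where $c$ is an integer constant. Applying the theorem with $(c+1)k$ in place of $k$ gives a uniform guarantee.

\begin{corollary}\label{cor:uniform}
Fix $\Sigma\subset\R$ with $|\Sigma|\le n^{O(1)}$. With probability at least $1-n^{-k}$, a single matrix with $O(k\log^7n)$ rows allows exact polynomial time recovery of all $x\in\Sigma^n$ with $z(x)\le k$.
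\end{corollary}

We turn to the proof of Theorem~\ref{thm:real}, beginning with the resources. One copy of \Refine{} has $O(\log n)$ levels, $O(\log n)$ rates, and $R=O(k\log^2n)$ cells for each level and rate. A cell has $O(\log^\kappa n)$ rows. This makes $O(k\log^{\kappa+4}n)$ rows, which dominates the remaining sketches, and we use $O(\log n)$ copies. For the running time, $D_0$ has polynomial size, and
\[
|D_{\ell+1}|\le1+n^2R\lceil\log(n/\eta)\rceil
\]
whatever the size of $D_\ell$. So there are polynomially many calls to \Select, each with polynomially many candidates. The other steps are sorting and least squares.

Most of the work lies in the following guarantee, which holds for all three weights.

\begin{lemma}\label{lem:refine}
Fix $x$ and $\hat x$. With probability at least $1-n^{-5k}$, the output of \Refine{} satisfies
\[
w(x-\hat x')\le\tfrac12\,w(x-\hat x)+500\Lambda\cdot\err_k(x).
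\]
\end{lemma}

For the rest of the section let $y$ attain $\err_k(x)$, and put $e=x-y$ and $r=x-\hat x$. We judge a dictionary by how well it covers the windows of $y$, over all starting positions:
\[
f_\ell(i)=\min_{d\in D_\ell}w\big(y_{[i,i+m_\ell)}-d\big),\qquad \Phi_\ell=\frac1{m_\ell}\sum_{i\in\Z_n}f_\ell(i).
\]
Every position lies in $m_\ell$ windows, so $\Phi_\ell$ is on the scale of an error on the whole signal. We show that it grows slowly with $\ell$.

Fix a level $\ell<L$, and write $m=m_\ell$ and $h=h_\ell$. Condition on $G_0$ and on the cells of the earlier levels. This determines $D_\ell$ and leaves the cells of level $\ell$ independent. Consider a successful call to \Select{} for a half $I$, in a cell with set $U$, and let $u$ be the fit of $I$. Apply \eqref{eq:select} with $v=r^U$ and $v'=r^U-e^I$. On $I$ the vector $v'$ equals $y_I-\hat x_I$. Outside $I$ the candidates and the output vanish, and $v'$ has weight $\nu=w(r^{U\setminus I})$. Therefore
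\[
w(y_I-u)+\nu\le(1+\eta)\Big(\min_{d\in D_\ell}w(y_I-d)+\nu\Big)+21\,w(e_I),
\]
and so
\begin{equation}\label{eq:half}
w(y_I-u)\le(1+\eta)\min_{d\in D_\ell}w(y_I-d)+21\,w(e_I)+\eta\,w(r^U).
\end{equation}

The last term includes the interference from the other windows in the cell. To control it, let
\[
b(i)=w\big(r_{[i,i+2m)}\big),\qquad B=\sum_{i}b(i)=2m\,w(r).
\]
We say that a cell of rate $\rho$ \emph{serves} $i$ if $i\in P$, all calls to \Select{} for the cell succeed, and $\sum_{j\in P\setminus\{i\}}b(j)\le4\rho B$. In that case $w(r^U)\le b(i)+4\rho B$. Adding \eqref{eq:half} over the two halves, the cell's fit of $[i,i+2m)$ differs from $y_{[i,i+2m)}$ by weight at most
\begin{equation}\label{eq:window}
F(i)+8\eta\rho B,\qquad\text{where}\quad F(i)=(1+\eta)\big(f_\ell(i)+f_\ell(i+m)\big)+21\,w\big(e_{[i,i+2m)}\big)+2\eta\,b(i).
\end{equation}
The decoder does not know which windows are served. It does not need to, since extra strings in a dictionary cannot increase $\Phi$.

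\begin{example}
Suppose that any one of $N$ windows would be a good representative of its class. We expect one of them to be served at rate about $1/(RN)$, where the interference is about $B/(RN)$. Copying its fit to $N$ places multiplies the error by $N$, so the total does not depend on $N$. A pattern that fills half the signal and a pattern that occurs once thus cost about the same.
\end{example}

The next lemma says that all classes can be served at such rates, on average, with an exponentially small failure probability. Its proof is in Appendix~\ref{app:real}.

\begin{lemma}\label{lem:serve}
Let $H_1,\dots,H_{K'}$, with $K'\le K$, be disjoint nonempty subsets of $\Z_n$ that do not depend on the cells of level $\ell$. With probability at least $1-\exp(-10K)$ there are rates $\rho_1,\dots,\rho_{K'}$ such that, for each $\alpha$, a cell of rate $\rho_\alpha$ serves some member of $H_\alpha$, and $\sum_\alpha\rho_\alpha|H_\alpha|\le3\eta$.
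\end{lemma}

\begin{lemma}\label{lem:level}
With probability at least $1-\exp(-10K)$,
\[
\Phi_{\ell+1}\le(1+4\eta)\Phi_\ell+22\,w(e)+51\eta\,w(r).
\]
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_{K'}$ be the classes from Lemma~\ref{lem:classes}, and let $F_\alpha$ be the average of $F$ over $Q_\alpha$. Put
\[
H_\alpha=\{i\in Q_\alpha:F(i)\le(1+\eta)F_\alpha\}.
\]
By Markov's inequality, $|H_\alpha|\ge\eta|Q_\alpha|/2$. These sets do not depend on the cells of level $\ell$, so we may assume the conclusion of Lemma~\ref{lem:serve} for them.

Let $i\in H_\alpha$ be served at rate $\rho_\alpha$, and let $j\in Q_\alpha$. The string $y_{[j+h,j+2m-h)}$ has length $m_{\ell+1}$ and occurs in $y_{[i,i+2m)}$. The corresponding substring of the fit is in $D_{\ell+1}$. By \eqref{eq:window},
\[
f_{\ell+1}(j+h)\le(1+\eta)F_\alpha+8\eta\rho_\alpha B .
\]
Summing over all $j$ and using $\eta|Q_\alpha|\le2|H_\alpha|$ gives
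\[
m_{\ell+1}\Phi_{\ell+1}\le(1+\eta)\sum_iF(i)+16B\sum_\alpha\rho_\alpha|H_\alpha|\le(1+\eta)\sum_iF(i)+48\eta B .
\]
Now $\sum_iF(i)=2m\big((1+\eta)\Phi_\ell+21w(e)+2\eta w(r)\big)$, while $B=2m\,w(r)$ and $m_{\ell+1}\ge2m(1-\eta)$. Hence
\[
\Phi_{\ell+1}\le\frac{(1+\eta)^2\Phi_\ell+21(1+\eta)w(e)+(50+2\eta)\eta\,w(r)}{1-\eta},
\]
and the lemma follows since $\eta\le1/100$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Over $\F_q$ we have $\Phi_0=0$. Over $\R$, Fact~\ref{fact:gauss} gives $\|r\|_2/2\le\|G_0r\|_2\le2\|r\|_2$ with probability at least $1-n^{-6k}$. Then $|r_i|\le(4n/\eta)\theta$ for all $i$, so every $x_i$ is within $\theta\le\eta\|r\|_2/n\le\eta\|r\|_p/n$ of a member of $D_0$. In either case $\Phi_0\le2w(e)+2\eta\,w(r)$.

Suppose also that Lemma~\ref{lem:level} holds at every level and that the last call to \Select{} succeeds. The total failure probability is at most $L\exp(-10K)+2n^{-6k}\le n^{-5k}$. Since $L+1\le2\Lambda$ and $(1+4\eta)^L\le2$,
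\[
\Phi_L\le4\Lambda\big(22\,w(e)+51\eta\,w(r)\big).
\]
The average of $f_L(i)+f_L(i+m_L)$ over $i$ is $2m_L\Phi_L/n\le2\Phi_L$. Thus some candidate $c^*$ in the last step has $w(y-c^*)\le2\Phi_L$. Applying \eqref{eq:select} with $v=x$ and $v'=y$,
\[
w(x-\hat x')\le2w(e)+2w(y-\hat x')\le5\Phi_L+44\,w(e)\le484\Lambda\,w(e)+1020\Lambda\eta\,w(r).
\]
Finally, $1020\Lambda\eta<1/2$.
\end{proof}

When independent copies of \Refine{} are applied in sequence, the input of each copy is independent of its measurements. So for a fixed start $\hat x_0$, the estimate $\hat x_t$ after $t$ copies satisfies
\begin{equation}\label{eq:iterate}
w(x-\hat x_t)\le2^{-t}w(x-\hat x_0)+1000\Lambda\cdot\err_k(x)
\end{equation}
with probability at least $1-tn^{-5k}$.

Algorithm~\ref{alg:real} feeds $\mathcal E$ vectors that depend on its earlier outputs, so \eqref{eq:iterate} does not apply directly. However, until a good estimate has been found, each split separates the small values of $y$ in a part from the large ones. Only $2^{k-1}$ partitions can arise in this way, and we can afford a union bound over them. Appendix~\ref{app:real} makes this precise and proves the following.

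\begin{lemma}\label{lem:list}
With probability at least $1-n^{-2k}$, the list in Algorithm~\ref{alg:real} contains a vector $u$ with $\|x-u\|_p\le4(1000\Lambda)^{1/p}\|e\|_p$.
\end{lemma}

The list is independent of $S_{\rm fin}$. By \eqref{eq:select} with $v=v'=x$, the final selection loses a factor of at most $1+\eta$, except with probability $n^{-2k}$. This proves Theorem~\ref{thm:real}.

\section{Finite Fields}\label{sec:finite}

\begin{definition}[Finite field model]
A scheme in the \emph{finite field model} is a distribution over matrices $A$ with entries in $\F_q$, together with a decoder. The signal $x\in\F_q^n$ is fixed before $A$ is drawn. Given $Ax$, the decoder must output $\hat x$ whose Hamming distance from $x$ is small compared with $\err_k(x)$.
\end{definition}

\subsection{Our Scheme}

Hamming distances are integers of size at most $n$, so here it is enough to iterate. We apply $\Lambda+1$ independent copies of \Refine, starting from the zero vector.

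\begin{theorem}\label{thm:finite}
For $q\le n^{O(1)}$ there is a scheme in the finite field model with $O(k\log^9n)$ measurements and a polynomial time decoder such that, for every $x\in\F_q^n$, with probability at least $1-n^{-k}$,
\[
w(x-\hat x)\le O(\log n)\cdot\err_k(x).
\]
\end{theorem}

\begin{proof}
Each copy has $O(k\log^8n)$ rows and decodes in polynomial time. By \eqref{eq:iterate}, $w(x-\hat x)\le1/2+1000\Lambda\cdot\err_k(x)$, except with probability $(\Lambda+1)n^{-5k}$. Both $w(x-\hat x)$ and $1000\Lambda\cdot\err_k(x)$ are integers, so the term $1/2$ can be dropped.
\end{proof}

The union bound used for Corollary~\ref{cor:uniform} gives one matrix $A$ that works for all $x$ with $z(x)\le k$. If $Ac=0$ and the word $c+x$ is received, its syndrome is $Ax$. From this we recover $x$, and then $c$.

\begin{corollary}
For $q\le n^{O(1)}$ there is a linear code in $\F_q^n$ of redundancy $O(k\log^9n)$ that corrects, in polynomial time, every additive error $x$ with $z(x)\le k$. A random code from our construction has this property with probability at least $1-n^{-k}$.
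\end{corollary}

The same measurements can exploit side information. Let $\xi$ be a string over $\F_q$ of length at most $n$, which need not be compressible. Define $\gamma(y\mid\xi)$ as we defined $\gamma(y)$, but exempting the substrings of $y$ that occur in $\xi$. If $y$ can be cut into $k$ phrases, each of which is a single symbol, a copy starting further left, or a substring of $\xi$, then $\gamma(y\mid\xi)\le k$.

\begin{theorem}
Suppose that $\xi$ is fixed before the matrix is drawn and is given only to the decoder. Then Theorem~\ref{thm:finite} holds with $\err_k(x)$ replaced by $\min\{w(x-y):\gamma(y\mid\xi)\le k\}$.
\end{theorem}

\begin{proof}
The decoder adds to each $D_\ell$ the at most $n$ substrings of $\xi$ of length $m_\ell$. In the proof of Lemma~\ref{lem:level}, set aside every $j$ for which $y_{[j,j+2m)}$ occurs in $\xi$. For these $j$ we have $f_{\ell+1}(j+h)=0$. The proof of Lemma~\ref{lem:classes} partitions the remaining positions into at most $K$ classes. Since $F\ge0$, summing over those classes gives the same bound on $\Phi_{\ell+1}$. No other step in the proof of Theorem~\ref{thm:finite} uses the structure of $y$.
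\end{proof}

\subsection{Lower Bound on the Number of Measurements}

The usual counting and dimension arguments for sparse vectors show that our schemes use the optimal number of measurements up to logarithmic factors, even among inefficient decoders.

\begin{theorem}
Let $5\le k\le n$ and $j=\lfloor(k-2)/3\rfloor$. Suppose that a scheme with $s$ measurements recovers each $x$ with $z(x)\le k$ exactly with probability at least $1/2$. Over $\F_q$ we have $q^s\ge\frac12\binom nj(q-1)^j$, and over $\R$ we have $s\ge k-2$.
\end{theorem}

\begin{proof}
A run of zeros needs at most two phrases, so a vector with $j$ nonzero entries has at most $3j+2\le k$. Over $\F_q$, some fixing of the randomness recovers half of these vectors, and those vectors must have distinct measurements. Over $\R$, let $x$ be standard Gaussian on its first $k-2$ positions and zero elsewhere, so that $z(x)\le k$. If $s<k-2$, then given $A$ and $Ax$ the signal is Gaussian on an affine space of positive dimension. Any guess is then correct with probability zero.
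\end{proof}

\section{Conclusion}

Up to logarithmic factors, a signal can be sensed linearly and decoded efficiently from as few numbers as LZ77 would use to store it. The decoder needs no model of the signal beyond a bound on its compressed size, and it tolerates signals that are only approximately repetitive.

Several questions remain. We have not tried to minimize the powers of $\log n$, and we do not know whether $O(k\log n)$ measurements suffice for efficient decoding of signals with $k$ phrases. Our approximation factors arise because the noise $e$ is charged once per level, and a constant factor would need a way around this. It would also be interesting to decode in time $\poly(k,\log n)$, or to construct the matrices deterministically.

\appendix

\section{Constructing Selection Sketches}\label{app:select}

We prove Lemma~\ref{lem:select} first for the two weights that obey the triangle inequality, and then for the squared Euclidean norm.

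\begin{proof}[Proof of Lemma~\ref{lem:select} for $\ell_1$ and Hamming weight]
Let $\varepsilon=\eta/3$. Suppose that the weight of any fixed vector $u$ can be estimated from $Su$ within a factor $1\pm\varepsilon$, with failure probability $\beta/M$. \Select{} computes $S(v-c)$ for every candidate and returns the one with the smallest estimate. With probability at least $1-\beta$ all estimates are accurate, and then $w(v-c)\le(1+\eta)w(v-c^*)$ for every $c^*\in C$. Using the triangle inequality twice,
\[
w(v'-c)\le(1+\eta)\,w(v'-c^*)+(2+\eta)\,w(v-v').
\]
It remains to supply the estimators.

For $\ell_1$ we use Indyk's sketch \cite{Ind}. If $S$ has $O(\varepsilon^{-2}\log(2M/\beta))$ rows of independent standard Cauchy variables, then the median of the absolute values of the entries of $Su$ is $(1\pm\varepsilon)\|u\|_1$, except with probability $\beta/M$.

For Hamming weight we use random parity tests in the manner of \cite{KOR}. For each $1\le j\le\Lambda+1$ take $O(\varepsilon^{-2}\log(nM/\beta))$ rows. Each entry of these rows is, independently, a uniform element of $\F_q$ with probability $2^{-j}$ and zero otherwise. If $w(u)=W$, such a row has a nonzero product with $u$ with probability $(1-1/q)\pi_j(W)$, where $\pi_j(W)=1-(1-2^{-j})^W$. By Hoeffding's inequality we learn every $\pi_j(W)$ to within $\varepsilon/32$, except with probability $\beta/M$. Output the least $W'\in\{0,\dots,n\}$ for which every $\pi_j(W')$ is within $\varepsilon/32$ of the observed value, or $0$ if there is none.

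Suppose the observed values are accurate and $W'\ne W$. Let $a<b$ be these two numbers, and choose $j$ with $2b\le2^j<4b$. Then
\[
\frac\varepsilon{16}\ge\pi_j(b)-\pi_j(a)=\sum_{i=a}^{b-1}2^{-j}(1-2^{-j})^i\ge\frac{b-a}{8b}.
\]
Hence $a\ge(1-\varepsilon/2)b$, and $W'=(1\pm\varepsilon)W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select} for the squared Euclidean norm]
Let $\varepsilon=\sqrt{\eta/20}\le1/100$, and let $S$ be Gaussian with $O(\varepsilon^{-2}\log(2M/\beta))$ rows. With probability at least $1-\beta$, Fact~\ref{fact:gauss} holds for each of the at most $M^3$ subspaces spanned by $v$ and up to three candidates. Assume that it does. Write $\|\cdot\|$ for the Euclidean norm and $|u|=\|Su\|$.

\Select{} first finds the candidate $c_1$ that minimizes $|v-c_1|$. It then returns the point $c$ that minimizes $|v-c|$ over all segments joining $c_1$ to a candidate. Fix $c^*\in C$, and let
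\[
X=|v-c|^2\ \le\ X_1=|v-c_1|^2\ \le\ X^*=|v-c^*|^2 .
\]
The point $Sc$ is the projection of $Sv$ onto a segment that contains $Sc_1$, so $|c-c_1|^2\le X_1-X\le X^*-X$. The midpoint of $c_1$ and $c^*$ was among the points considered, so $X\le(X_1+X^*)/2-|c_1-c^*|^2/4$. This gives $|c_1-c^*|^2\le4(X^*-X)$. By the triangle inequality,
\[
|c-c^*|^2\le9(X^*-X).
\]

Put $u=v-c^*$ and $\Delta=c-c^*$. Since $X^*-X=2\langle Su,S\Delta\rangle-|\Delta|^2$, we have $2\langle Su,S\Delta\rangle\ge\frac{10}9|\Delta|^2$. The vectors $u$ and $\Delta$ lie together in one of the subspaces above, and $\frac{10}9(1-\varepsilon)\ge1.1$. Therefore
\[
2\langle u,\Delta\rangle\ge1.1\|\Delta\|^2-2\varepsilon\|u\|\|\Delta\| .
\]
Now let $v'$ be arbitrary and put $g=v-v'$, so that $v'-c^*=u-g$. Then
\begin{align*}
\|v'-c\|^2-\|v'-c^*\|^2&=\|\Delta\|^2-2\langle u,\Delta\rangle+2\langle g,\Delta\rangle\\
&\le-0.1\|\Delta\|^2+2\big(\varepsilon\|u\|+\|g\|\big)\|\Delta\|\\
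&\le10\big(\varepsilon\|u\|+\|g\|\big)^2\\
&\le10\big(\varepsilon\|v'-c^*\|+1.01\|g\|\big)^2\ \le\ \eta\|v'-c^*\|^2+21\|g\|^2 .\qedhere
\end{align*}
\end{proof}

\section{Deferred Proofs for Real Signals}\label{app:real}

\begin{proof}[Proof of Lemma~\ref{lem:serve}]
We first show that, for any fixed $H\subseteq\Z_n$ and any one cell of rate $\rho$,
\begin{equation}\label{eq:onecell}
\Pr[\text{the cell serves a member of }H]\ge\tfrac14\min\big(\rho|H|,\tfrac14\big).
\end{equation}
Since $1/(4\rho)$ is an integer, we may pass to a subset and assume that $\rho|H|\le1/4$. Fix $i\in H$ and condition on $i\in P$. Each of the following events has conditional probability at most $1/4$.
\begin{itemize}
\item Another member of $H$ is in $P$. This is a union bound.
\item $\sum_{j\in P\setminus\{i\}}b(j)>4\rho B$. This is Markov's inequality.
\item A call to \Select{} for the cell fails. Given $P$, there are at most $2n$ calls, their inputs $r^U$ and their candidates are fixed, and each fails with probability at most $1/(8n)$.
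\end{itemize}
So with probability at least $\rho/4$ we have $P\cap H=\{i\}$ and the cell serves $i$. These events are disjoint for different $i$, which proves \eqref{eq:onecell}.

Say that $\alpha$ is \emph{missed} at rate $\rho$ if no cell of that rate serves a member of $H_\alpha$. Let $T=64K$, so that $T\le R/4$ and $T+K=\eta R$. Fix nonnegative integers $t_1,\dots,t_{K'}$ with sum $T$. For each $\alpha$ with $t_\alpha>0$, let $\sigma_\alpha$ be the smallest rate with $R\sigma_\alpha|H_\alpha|\ge t_\alpha$. It exists because the rate $1/4$ qualifies. Call the vector $(t_\alpha)$ \emph{bad} if every $\alpha$ with $t_\alpha>0$ is missed at rate $\sigma_\alpha$.

For a rate $\rho$, let $H^\rho$ be the union of the sets $H_\alpha$ with $\sigma_\alpha=\rho$, and let $T_\rho$ be the sum of the corresponding $t_\alpha$. The sets are disjoint, so $T_\rho\le R\min(\rho|H^\rho|,1/4)$. By \eqref{eq:onecell}, the probability that none of the $R$ cells of rate $\rho$ serves a member of $H^\rho$ is at most $\exp(-T_\rho/4)$. Cells of different rates are independent. Hence the vector is bad with probability at most $\exp(-T/4)=\exp(-16K)$. There are at most $\binom{65K}{K}\le\exp(6K)$ vectors, so with probability at least $1-\exp(-10K)$ none is bad. Assume this from now on.

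Let $\mu_\alpha$ be the largest rate such that $\alpha$ is missed at that rate and at all smaller ones, with $\mu_\alpha=0$ if there is none. Suppose that $\sum_\alpha\lfloor R\mu_\alpha|H_\alpha|\rfloor\ge T$. Then we could choose integers $0\le t_\alpha\le R\mu_\alpha|H_\alpha|$ with sum $T$. We would have $\sigma_\alpha\le\mu_\alpha$ whenever $t_\alpha>0$, so this vector would be bad. It follows that
\[
\sum_\alpha\mu_\alpha|H_\alpha|<\frac{T+K}R=\eta .
\]
In particular $\mu_\alpha<1/4$, so there is a smallest rate $\rho_\alpha$ at which $\alpha$ is not missed. Either $\rho_\alpha=2\mu_\alpha$, or $\rho_\alpha$ is the smallest rate of all, which is at most $\eta/n$. Since $\sum_\alpha|H_\alpha|\le n$, we conclude that $\sum_\alpha\rho_\alpha|H_\alpha|\le2\eta+\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Let $\lambda=(1000\Lambda)^{1/p}$. Call a partition of $\Z_n$ \emph{regular} if each part is the set of all positions where $y$ lies in some interval. Since $y$ has at most $k$ distinct values, there are at most $2^{k-1}$ regular partitions, and each has at most $k$ parts.

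The space spanned by $x$ and the indicator vectors of the level sets of $y$ has dimension at most $k+1$. Except with probability $n^{-5k}$, the matrix $G$ satisfies Fact~\ref{fact:gauss} on this space with $\varepsilon=1/2$. Condition on such a $G$. For every regular $\Pi$ and every $v$ constant on its parts, we then have
\begin{equation}\label{eq:regress}
\|x-x_\Pi\|_2\le2\|x-v\|_2 .
\end{equation}
The vectors $x_\Pi$ are now fixed, and are independent of the measurements behind $\mathcal E$. By \eqref{eq:iterate} and our choice of $t$, except with probability $2^{k-1}tn^{-5k}$ every regular $\Pi$ satisfies
\begin{equation}\label{eq:epoch}
\|x-\mathcal E(x_\Pi)\|_p\le\frac{\|x-x_\Pi\|_p}{20n^2}+\lambda\|e\|_p .
\end{equation}
The two failure probabilities add up to at most $n^{-2k}$. The rest of the argument is deterministic.

Consider an iteration that begins with a regular partition $\Pi$, as the first one does. Let $g$ be the largest gap between consecutive values of $y$ within a part, with $g=0$ if $y$ is constant on every part. Some vector that is constant on the parts is within $kg$ of $y$ in each coordinate. By \eqref{eq:regress},
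\[
\|x-x_\Pi\|_p\le\sqrt n\,\|x-x_\Pi\|_2\le2\sqrt n\big(\|e\|_2+\sqrt n\,kg\big)\le2n^2\big(\|e\|_p+g\big).
\]
By \eqref{eq:epoch}, the vector $u=\mathcal E(x_\Pi)$ satisfies
\[
\|x-u\|_p\le g/10+(\lambda+0.1)\|e\|_p .
\]
If $g\le20(\lambda+2)\|e\|_p$, this is at most $4\lambda\|e\|_p$ and we are done.

Otherwise $g>0$, and
\[
\|y-u\|_\infty\le g/10+(\lambda+1.1)\|e\|_p<3g/20 .
\]
The gap of width $g$ in $y$ then leaves a gap of width more than $7g/10$ among the entries of $u$ in the same part. So the algorithm splits some part at a gap of width more than $7g/10$. If $i$ lies above that gap and $j$ below it, then $y_i-y_j>7g/10-3g/10>0$. The new partition is therefore regular, and it has one more part.

If the second case occurred in all $k$ iterations, we would end with a regular partition that has $k+1$ parts. This is impossible, so the first case occurs in some iteration.
\end{proof}

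\end{document}
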